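\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dv}{div}

\title[Non-uniqueness in inverse EM obstacle scattering]{Finitely many far-field patterns do not determine a perfectly conducting obstacle}
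\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper deals with the inverse scattering problem for time-harmonic electromagnetic waves and perfectly conducting obstacles.

We prove that, for any wavenumber and any finite family of incident plane waves, there are two distinct $C^\infty$ obstacles, with connected complements, whose far-field patterns coincide in all directions for each of these waves. In particular, the problem of unique determination by a single measurement has a negative answer for the Maxwell system. The obstacles have finitely many components.

The proof rests on two results: the exact control of the tangential electric field on a torus by sources on its two sides, and a convex integration scheme which makes many solutions satisfy the boundary condition on the same smooth surface.
\end{abstract}

\maketitle

\section{Introduction}

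Let $\Sigma\subset\mathbb R^3$ be an obstacle, that is, the closure of a bounded Lipschitz open set with connected complement. If $\Sigma$ is perfectly conducting and is illuminated by the plane wave
\begin{equation}\label{plane}
\E^i(\bx)=\bp\,\rme^{\rmi k\bd\cdot\bx},\qquad k>0,\quad\bd\in\mathbb S^2,\quad\bp\in\mathbb C^3,\quad\bp\cdot\bd=0,
\end{equation}
then the total electric field solves
\begin{equation}\label{direct}
\left\{\begin{array}{ll}
\nabla\wedge\nabla\wedge\E-k^2\E=0,\quad \E=\E^i+\E^s&\text{in }\mathbb R^3\setminus\Sigma\\
\nu\wedge\E=0&\text{on }\partial\Sigma\\
(\nabla\wedge\E^s)\wedge\bx-\rmi k|\bx|\E^s\to0&\text{as }|\bx|\to\infty.
\end{array}\right.
\end{equation}
At infinity $\E^s$ behaves as $|\bx|^{-1}\rme^{\rmi k|\bx|}\E_\infty(\bx/|\bx|)$. One scattering measurement consists of the far-field pattern $\E_\infty$, on the whole of $\mathbb S^2$, for one incident wave. We ask how many measurements are needed to determine $\Sigma$.

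At a fixed wavenumber, all directions and polarisations together are enough, see \cite[Chapter~7]{CK}. It has long been expected, both for acoustic and for electromagnetic waves, that one measurement, or at least finitely many, should also be enough. This is known as Schiffer's problem, see \cite{CDLZ,LRX}.

Several results support this expectation. A sound-soft obstacle of known maximal size is determined by finitely many measurements \cite{CS}, and one measurement gives local uniqueness \cite{SU}. An almost sure version of uniqueness is proved in \cite{Liu2}. One measurement determines a sound-soft polyhedral scatterer \cite{CY,AR} and a perfectly conducting polyhedral obstacle \cite{Liu}; see also \cite{Ron}. The work closest to ours is that of Liu, Rondi and Xiao \cite{LRX}, who proved stability estimates for conducting polyhedra and singled out the case of general obstacles as open. In the opposite direction, \cite{BCN} constructs penetrable inclusions which are invisible for finitely many incident and finitely many observation directions. That is a system of finitely many scalar equations.

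We show that the expectation is false for the Maxwell system. \emph{For every $k>0$ and every finite family of plane waves \eqref{plane}, there are two distinct $C^\infty$ obstacles which have the same far-field pattern for each wave of the family.} This is Theorem~\ref{main}. It follows that stability estimates for polyhedra, such as those of \cite{LRX}, cannot be uniform in the size of the faces, Corollary~\ref{poly}. Our obstacles depend on the family, are large compared with the wavelength, and are not connected. We do not settle the problem for connected obstacles or for several wavenumbers.

Let us describe the proof. We construct an obstacle whose $N$ total fields also have zero tangential component on a closed surface $\Gamma$ around one of its components. Filling $\Gamma$ then gives a second obstacle with the same data. This means solving $4N$ real equations on $\Gamma$, whereas the shape of a surface is one real function. The problem is overdetermined already for $N=1$, and we use three ingredients to solve it.

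The first is geometric. We take for $\Gamma$ a long thin torus, with a wire inside it and rings around it. Consider an evanescent wave on the wire, or on a ring, which oscillates in the transversal direction. We show that its trace on $\Gamma$ can be cancelled exactly by exponentially smaller sources in the wire and the rings, Propositions~\ref{screen} and~\ref{packets}. Hence we may keep the condition on $\Gamma$ exact, and solve the boundary condition on the wire and the rings only modulo transversal oscillations.

The second ingredient removes the remaining, slowly varying, error. We show that the four-wave interactions of small corrugations act on slowly varying fields as an arbitrary symmetric differential operator, Proposition~\ref{rank}. One such operator can correct any finite number of fields at once, Lemma~\ref{algebra}. The use of corrugations goes back to Nash \cite{Nas}, repeated corrections at a fixed frequency to K\"all\'en \cite{Kal}, and the algebraic solution of underdetermined linear equations to Gromov \cite{Gro}.

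The third ingredient is a distant cloud of small conductors, which turns the plane waves approximately into the incident fields we need, Proposition~\ref{cloud}. Shaping waves by many small bodies is a known idea, see \cite{Ram,BS}.

The paper is organised as follows. Section~\ref{sec2} contains the notations and the statement on clouds. In Section~\ref{sec3} we construct the reference configuration and prove the control results. Section~\ref{sec4} treats evanescent waves and corrugations, and Section~\ref{sec5} the iteration. The main theorem is stated and proved in Section~\ref{sec6}. The Appendix contains the proofs of Propositions~\ref{cloud} and~\ref{cavity}.

\section{The electromagnetic scattering problem}\label{sec2}

\subsection{Notations and classical facts}
Dot products and transposes are bilinear, and $\bx^2=\bx\cdot\bx$. Let $L=\nabla\wedge\nabla\wedge{}-k^2$. A \emph{field} is a solution of $LE=0$. It is \emph{radiating} if it satisfies the last condition in \eqref{direct}. The radiating solution of $LE=J$, for compactly supported $J$, is
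$$\cG J=(1+k^{-2}\nabla\dv)\Big(\frac{\rme^{\rmi k|\cdot|}}{4\pi|\cdot|}*J\Big).$$
The kernel of $\cG$ is holomorphic where $\Re(\bx-\by)^2>0$. If $\mathsf R_s$ are the rotations about an axis, we say that $E$ has \emph{index} $n$ when $\mathsf R_{-s}E(\mathsf R_s\bx)=\rme^{\rmi ns}E(\bx)$.

On a closed surface $S$ with exterior normal $\nu$, the \emph{trace} $e$ of $E$ is its tangential part, its \emph{current} is $j=\nu\wedge(\nabla\wedge E)$, and $U=(e,j)$ are its \emph{Cauchy data}. We identify tangential vectors with $1$-forms. The surface divergence of the current is $\dv j=-k^2E\cdot\nu$. By Green's formula, the \emph{flux} of two fields,
\begin{equation}\label{flux}
\int_S(e\cdot j'-e'\cdot j),
\end{equation}
does not change when $S$ is deformed in their common domain.

We use the following classical facts.
\begin{enumerate}[(F1)]
\item Outside a smooth obstacle there is a unique radiating field with a given trace. In a smooth bounded domain a field with trace $f$ exists if and only if $\int f\cdot j=0$ for the currents $j$ of all eigenfunctions, that is, of all fields with zero trace. Cauchy data determine a field. See \cite{CK,Mon}.
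\item The problem $(\Delta+k^2)E=0$, with given trace and $\dv E=0$ on the boundary, is elliptic. It has local parametrices \cite[Chapter~XX]{Hor} and satisfies local smooth and analytic estimates up to the boundary \cite[Chapter~6]{Mor}.
\item A field defined near a compact set with connected complement is a uniform limit on that set of entire fields, and in fact of linear combinations of plane waves \cite{Mal,CK}.
\item A bounded field in a ball of radius $\varrho$ extends holomorphically, with a bound, to the concentric complex ball of radius $\varrho/2$.
\end{enumerate}

\subsection{Shaping the incident waves}
From now on $\E^i_l=\bp_l\rme^{\rmi k\bd_l\cdot\bx}$, $l=1,\dots,N$, are linearly independent plane waves. For a smooth obstacle $F$, we denote by $\cF w$ the field scattered by $F$ alone when the incident field is $w$. We say that $F$ is \emph{$\eta$-weak} for the ball $B_\varrho$ if it lies outside $\overline{B_\varrho}$ and
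$$\sup_{B_\varrho}|\cF w|\le\eta\,[w],\qquad [w]=\sup_{\varrho-1\le|\bx|\le\varrho}|w|,$$
for all radiating fields $w$ in $\{|\bx|>\varrho-2\}$.

\begin{prop}\label{cloud}
Let $V_1,\dots,V_N$ be entire fields, $\varrho>2$ and $\eta>0$. There is a finite union $F$ of disjoint solid spheroids which is $\eta$-weak for $B_\varrho$ and satisfies $|\E^i_l+\cF\E^i_l-V_l|\le\eta$ in $B_\varrho$ for every $l$.
\end{prop}

The proof is in the Appendix.

\section{The reference configuration}\label{sec3}

\subsection{The torus, the wire and the rings}
Let $I$ be a large integer and $2\pi R=10I$. We use the coordinates
$$\mathsf P(r,\theta,z)=\big((R+r\cos\theta)\cos(z/R),\,(R+r\cos\theta)\sin(z/R),\,r\sin\theta\big)$$
and set $W=\{r\le1\}$ and $\Gamma=\partial W$. For a small $a>0$ and $\bb\in\mathbb R^N$ with $\sum|b_l|<a/4$, the \emph{wire} is
$$T_0=\Big\{r\le a+\sum_{l=1}^Nb_l\cos(2(l+1)\theta)\Big\}.$$
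For $i=1,\dots,I$, the \emph{ring} $T_i$ is the closed $4$-neighbourhood of the circle $\{r=100,\ z=10i\}$, and $T_i^+$ is the closed $4.1$-neighbourhood. The \emph{cores} are the closed $3$-neighbourhoods of these circles and the set $\{r\le a/2\}$. We put $\mathcal N=\{r\le2a\}\cup\bigcup_iT_i^+$. Each of $T_0,\dots,T_I$ is a solid of revolution, and indices near $T_i$ always refer to its own axis.

We set
$$\rho_1=\log(4/a)+2,\quad\rho_2=\log(1/(8a))-1,\quad\rho_*=\rho_1+7,\quad r_*=10\rme^{\rho_*}.$$
Notice that $0<\rho_1-\rho_2<7$. We first choose $a$ small, with $\rho_2\ge60$, then $R$ large, and finally $k$ and $\bb$. The choice of $k$ is harmless, since the obstacles can be dilated at the end. The next result is proved in the Appendix.

\begin{prop}\label{cavity}
For all small $a$, and then all large $I$, there are $k$, $\bb$ and distinct positive integers $n_1,\dots,n_N$ with the following properties. The number $k^2$ is not an eigenvalue of $W$. For each $l$, it is a simple eigenvalue of the cavity $\Omega=\{r<1\}\setminus T_0$ among the fields of index $n_l$. The Jacobian of these $N$ eigenvalues with respect to $\bb$ is invertible.
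\end{prop}

We fix an integer $n_0$ larger than twice the modulus of every index occurring in the eigenspace of $\Omega$ at $k^2$.

We parametrise each $\partial T_i$ in the natural way by a trigonometric polynomial $X_0$ of $x=(\varphi,\psi)\in\mathbb T^2$. Here $\psi$ is the angle of revolution and $\varphi$ runs along the meridian. We treat all the components at once and usually omit $i$.

The \emph{reference fields} $v_l^0$, $l=1,\dots,N$, are defined separately near each body. Near the wire, $v_l^0$ is the eigenfunction of index $n_l$. Near a ring, it is the total field produced when that ring alone scatters a nonzero entire field of index $l$. The reference fields have zero trace, and their currents $j_l^0$ are nonzero and analytic. Since the indices are distinct and positive, the $2N$ functions $\Re j_l^0$, $\Im j_l^0$ are linearly independent on each component. By analyticity and compactness there is an integer $P$ such that
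\begin{equation}\label{jets}
\text{the $P$-jets of $\Re j^0_l$, $\Im j^0_l$ are linearly independent at every point.}
\end{equation}
For any family indexed by $l$, the subscripts $\mathsf a,\mathsf b\in\{1,\dots,2N\}$ enumerate its real and imaginary parts.

\subsection{Exact control of the trace on $\Gamma$}
Let $\cA(\rho,\varkappa)$ be the space of bounded holomorphic functions of $(\theta,z)$, with the natural periods, in $\{|\Im\theta|<\rho,\ |\Im z|<\varkappa\}$. We call $\cA_1$ and $\cA_2$ the spaces of tangential vector fields on $\Gamma$ which belong to $\cA(\rho_1,4)$ and $\cA(\rho_2,203)$, respectively.

\begin{lem}\label{dist}
Let $R$ be large and $\bx=\mathsf P(1,\theta+\rmi t,z+\rmi t')$, with $\theta,z,t,t'$ real.
\begin{enumerate}[i\textnormal{)}]
\item If $|t|\le\rho_2+1$, $t'=0$ and $\by\in\{r\le2a\}$, then $\Re(\bx-\by)^2\ge1/4$.
\item Let $\mathsf R_s$ be the rigid rotation which acts as $\theta\mapsto\theta+s$ on $\{z=z_0\}$. If $|t|\le\rho_*$, $|t'|\le15$ and $\by\in\{20\le r\le r_*,\ |z-z_0|\le5\}$, then $\Re(\bx-\mathsf R_{\rmi t}\by)^2\ge1$.
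\end{enumerate}
\end{lem}

\begin{proof}
Write $\by=\mathsf P(r',\theta',z')$. The complex points involved lie within a distance independent of $R$ from $\mathsf P(0,0,z)$ and $\mathsf P(0,0,z')$. So the claims hold when the latter points are far apart. Otherwise we let $R\to\infty$, and the coordinates become cylindrical. The limit in i) is at least $1-2r'\cosh t\ge1/2$. The limit in ii) is at least $(r'-1)^2-t'^2>1$.
\end{proof}

By i), a source in $\{r\le2a\}$ with finitely many indices produces a trace on $\Gamma$ in $\cA(\rho_2+1,204)$. A source in a ring with finitely many indices produces a trace in $\cA(\rho_1+1,5)$. To see this, integrate first along the orbits $s\mapsto\mathsf R_s\by$ and move the contour to $\Im s=\Im\theta$, which ii) allows. The same contour shift applies to a density on a circle $\{r=r_0,\ z=z_0\}$, $20\le r_0\le r_*$. If the density is bounded and holomorphic in $|\Im\theta|<\rho\le\rho_*$, then its field is bounded in $\cA(\rho,15)$ on $\Gamma$.

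\begin{lem}\label{cont}
Let $R$ be large, $\rho\le\rho_*$, and let $f\in\cA(\rho,\varkappa)$ be tangential. Let $E$ be the field in $W$, or the radiating field outside $W$, with trace $f$. Suppose that $a/4\le r_0\le101$ and
$$\rho'=\rho-|\log r_0|-1>0,\qquad\varkappa'=\varkappa-2|r_0-1|-1>0.$$
Then $E$ continues as a field to the shell between $r=1$ and $r=r_0$. There $E$ and $\nabla E$ are bounded in $\cA(\rho',\varkappa')$ by $C\|f\|$.
\end{lem}

\begin{proof}
We first estimate the current by a complex deformation in the manner of \cite{CT}. Let $\chi(r)$ have compact support, with $\chi=1$ for $r\le2$ and $\rho_*|r\chi'|$ small. Let $\Theta_s$ be the map $\theta\mapsto\theta+s\chi(r)$. It pulls the Euclidean metric back to
$$\rmd r^2+r^2(\rmd\theta+s\chi'\rmd r)^2+\big(1+R^{-1}r\cos(\theta+s\chi)\big)^2\rmd z^2.$$
For $|\Re s|<1$, $|\Im s|<\rho_*$ and $R$ large, this is holomorphic in $s$ and uniformly close to the Euclidean metric. The transformed Maxwell problems therefore have coefficients with positive definite real part. They form a holomorphic Fredholm family of index zero in $H(\mathrm{curl})$, once the exterior problem is truncated by the exact radiation condition on a large sphere.

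The problem is invertible at $s=0$, hence outside a discrete set. For real $s'$, the map $\Theta_{s'}$ conjugates the problems at $s$ and $s+s'$, so this discrete set is empty. The problems also commute with translations in $z$. Applying the solution operator to the complex translates of $f$, we find that the Fourier coefficients of $E$ and $\partial_rE$ on $\Gamma$, with respect to $\rme^{\rmi(m\theta+\xi z)}$, are bounded by $C\|f\|\rme^{-(\rho-1/4)|m|-(\varkappa-1/4)|\xi|}$.

Next, each Cartesian component $u$ of $E$ satisfies
$$(r\partial_r)^2u=-\partial_\theta^2u-r^2(1+R^{-1}r\cos\theta)^{-2}\partial_z^2u+\text{lower order terms}.$$
Consider the norm
$$\sum_{m,\xi}\rme^{(\rho-1/2-|\log r|)|m|+(\varkappa-1/2-2|r-1|)|\xi|}\big((1+|m|+r|\xi|)|\hat u|+|r\partial_r\hat u|\big).$$
For large $R$, multiplication by $(1+R^{-1}r\cos\theta)^{-2}$ has norm at most $2$ in these weighted $\ell^1$ spaces. Hence the equation makes the summands grow at a total rate at most $C+|m|+2r|\xi|$ with respect to $|\log r|$. The weights decay at the rate $|m|+2r|\xi|$. By Gronwall's inequality the norm stays bounded. Fourier truncation then gives a solution of the Cauchy problem with the stated bounds. It agrees with $E$ on one side of $\Gamma$ by uniqueness, and so it is a field by analyticity.
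\end{proof}

Sources in the wire thus control every trace in $\cA_1$. The point of the next result is that, with the help of the rings, the smaller width $\rho_2$ is enough.

\begin{prop}\label{screen}
There is a linear map which associates with $(f_1,f_2)\in\cA_1\times\cA_2$ a radiating field $\cS(f_1,f_2)$, defined outside the cores, with trace $f_1+f_2$ on $\Gamma$. On compact sets it is bounded by $C(\|f_1\|+\|f_2\|)$. The field $\cS(f_1,0)$ is regular in the rings.
\end{prop}

\begin{proof}
We define $\cS(f_1,0)$ by continuing the exterior field to $r>a/4$ with Lemma~\ref{cont}.

Now let $f$ be $\rme^{\rmi(m\theta+\xi z)}$ times one of the two unit coordinate vectors of $\Gamma$. In this proof $C$ is independent of $m$ and $\xi$. Continue the interior field $V$ with trace $f$ to $r\le101$. Let $J=L(\chi V)$, where $\chi(r)$ equals $1$ for $r\le99$ and vanishes near $r=101$. Then $\cG J=\chi V$ has trace $f$. By Lemma~\ref{cont}, for $\rho\in\{1,\rho_1+1\}$,
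$$|J|\le C\rme^{(\rho+6)|m|+202|\xi|}\quad\text{in }|\Im\theta|<\rho.$$

We move this source into the rings. Write $J$ as an integral of its slices $\{z=z'\}$. For each slice choose $i$ with $|z'-10i|\le5$, and let $G(s)$ be the field of the slice after it has been rotated to $z=10i+s$. Replace $G(z'-10i)$ by the Taylor polynomial of $G$ at $0$ with $22|m|$ terms, evaluated at $z'-10i$. Integrating in $z'$, we obtain a radiating field $\tilde V$ outside the cores of the rings.

By the contour shift above, $G$ is holomorphic in $|s|\le10$ with values in $\cA(\rho_1,4)$. Hence the trace $\tilde f$ of $\tilde V$ satisfies
$$\|f-\tilde f\|_{\cA_1}\le C2^{-22|m|}\rme^{(\rho_1+7)|m|+202|\xi|}\le C\rme^{(\rho_2-1)|m|+202|\xi|}.$$
A real point outside the cores has distance at least $2$ from the slice at $z=10i$. At such a point $G$ is holomorphic in $|s|\le1/2$. Therefore, since $\rho_2\ge60$,
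$$|\tilde V|\le C10^{22|m|}\rme^{7|m|+202|\xi|}\le C\rme^{(\rho_2-1)|m|+202|\xi|}.$$
We set $\cS(0,f)=\tilde V+\cS(f-\tilde f,0)$. The Fourier coefficients of $f_2\in\cA_2$ are bounded by $C\|f_2\|\rme^{-\rho_2|m|-203|\xi|}$, so we can sum over $m$ and $\xi$.
\end{proof}

We fix a ball $\mathbb B=B_\varrho$ so large that all the real and complex points considered so far have norm less than $\varrho/4$. From now on $F$ is $\eta$-weak for $\mathbb B$, with $\eta\le\eta_0$ and $\eta_0$ small. \emph{All estimates in $\mathbb B$ are uniform with respect to such $F$.}

\begin{cor}\label{complete}
Let $w$ be radiating in $\{|\bx|>\varrho-2\}$ and $(f_1,f_2)\in\cA_1\times\cA_2$. There is a radiating field $w'$ outside $F$ and the cores, depending linearly on the data, such that $w'$ has trace $f_1+f_2$ on $\Gamma$ and $w+w'$ has zero trace on $\partial F$. In $\mathbb B$, away from the cores,
$$|w'-\cS(f_1,f_2)|\le C\eta(\|f_1\|+\|f_2\|+[w]).$$
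\end{cor}

\begin{proof}
Take $w'=\cS(g,f_2)+\cF(w+\cS(g,f_2))$. By (F4), the condition on $\Gamma$ is an equation for $g\in\cA_1$ whose operator is the identity plus $O(\eta)$.
\end{proof}

We call \emph{correction} a radiating field, defined outside $F$ and a compact subset of the interior of $\bigcup_iT_i$, whose trace vanishes on $\Gamma$ and on $\partial F$.

\begin{lem}\label{moments}
There are corrections $w_{i\mathsf a}$, $1\le i\le I$, $1\le\mathsf a\le2N$, defined outside $F$ and the cores and uniformly bounded in $\mathbb B$ away from the cores, such that for $1\le i'\le I$
$$\int_{\partial T_{i'}}w_{i\mathsf a}\cdot j^0_{\mathsf b}=\delta_{ii'}\delta_{\mathsf{ab}}+O(\eta).$$
\end{lem}

\begin{proof}
By Corollary~\ref{complete} we may assume $F=\emptyset$. Let $\mathcal R$ be the Green operator of the exterior of $W$ with zero trace. If $J$ is a smooth source in the core of a ring, with finitely many indices, then $\cG J$ has a trace $f_1\in\cA_1$. So $\mathcal RJ=\cG J-\cS(f_1,0)$ is a correction.

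It suffices to show that our functionals are linearly independent on these fields. Let $j$ be a tangential density on the rings which annihilates all of them. By reciprocity $\mathcal Rj$ vanishes in the cores of the rings, hence inside the rings. Its trace is continuous across the rings, so it vanishes outside them too, by (F1). The jump of its current is $\pm j$, and thus $j=0$.
\end{proof}

\begin{lem}\label{density}
Let $f$ be a tangential trigonometric polynomial on $\Gamma$, and let $v$ be a field near $\bigcup_iT_i^+$. There are entire fields whose traces on $\Gamma$ tend to $f$ in $\cA_1$ and which tend to $v$ uniformly on $\bigcup_iT_i^+$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the closed space of pairs $(f,v)$, $f\in\cA_1$, which can be approximated in this way. Let $D$ be the set $\{20<r<r_*\}$ in the $(r,z)$ cylinder, with the closed discs of radius $4.2$ centred at the points $(100,10i)$ removed. It is connected. For large $R$, the discs contain the projections of the $T_i^+$.

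Consider the field of a density $\rme^{\rmi m\theta}\mathbf c$, $\mathbf c\in\mathbb C^3$, on the circle over $(r_0,z_0)\in D$. By Lemma~\ref{dist}, the pair it produces depends analytically on $(r_0,z_0)$. For $r_0>r_*/2$ the pair is in $\mathcal V$, by (F3) for $\{r\le r_*/2\}$ and (F4). Hence it is always in $\mathcal V$. By superposition, the same holds for $\cG J$ whenever $J$ is supported over a compact subset of $D$ and is bounded and holomorphic in $|\Im\theta|<\rho_1+1$.

We apply this to $J=L(\chi V)$, where $\chi=\chi(r,z)$, so that $\cG J=\chi V$. First let $V$ be the interior field with trace $f$, continued by Lemma~\ref{cont} and cut off between $r=30$ and $r=40$. This gives $(f,0)\in\mathcal V$. Then let $V$ be entire and let $\chi$ be a cutoff around one disc. With (F3), this gives $(0,v)\in\mathcal V$.
\end{proof}

\section{Evanescent waves and corrugations}\label{sec4}

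\subsection{Slow surfaces}
Let $\lambda$ be a large integer and $\epsilon_0$ a small constant. A \emph{slow surface} $S$ is given by real trigonometric polynomials $X$ of degree at most $\sqrt\lambda$ with $\|X-X_0\|_{C^{P+4}}\le\epsilon_0$. We call $t$ the signed distance from $S$, positive outside, and use the coordinates $(\varphi,\psi,t)$ near $S$.

If $\mu\ge\lambda$ is a fixed power of $\lambda$, we write $g=O_\mu(\varepsilon)$ when
$$|\partial_\varphi^\alpha\partial_\psi^\beta g|\le C_{\alpha\beta}\,\varepsilon\,\mu^\alpha\lambda^\beta\quad\text{for all }\alpha,\beta.$$
A term is \emph{negligible} if it is $O_\mu(\lambda^{-s})$ for an $s$ as large as we wish. All asymptotic series are truncated when the remainder is negligible, and we omit such terms. In a factor $\lambda^C$, the exponent never depends on the order of truncation, on the number of derivatives, or on the number $K$ introduced below.

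After magnification by $\sqrt\lambda$, slow surfaces have uniformly bounded geometry. Thus (F2) gives, with uniform constants, a pseudodifferential operator $\Lambda$ on $S$ which maps the trace of an exterior field to its current modulo smooth terms. Its kernel is supported within distance $\lambda^{-1/2}$ of the diagonal. We may take it real and, by Green's formula, symmetric. In the original scale it has the following properties.

First, if a field is smooth up to $S$ and bounded by $1$ in $\{0<t<\lambda^{-1/2}\}$, then
\begin{equation}\label{L1}
|\partial_x^\alpha(j-\Lambda e)|\le C_\alpha\lambda^{(1+|\alpha|)/2}.
\end{equation}
Second, for $|\zeta|\ge\lambda$ the symbol $\sigma$ and the principal symbol $\sigma_1$ satisfy $\partial_\zeta^\kappa\sigma=O_\lambda(|\zeta|^{1-|\kappa|})$ and $\partial_\zeta^\kappa(\sigma-\sigma_1)=O_\lambda(\lambda|\zeta|^{-|\kappa|})$. In particular $\Lambda$ maps $O_\mu(1)$ to $O_\mu(\lambda^C)$. For $A=O_{\lambda^3}(1)$ and $|\zeta|\ge\lambda^4$ we have, with $D=-\rmi\partial_x$,
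\begin{equation}\label{L2}
\Lambda_\zeta A:=\rme^{-\rmi\zeta\cdot x}\Lambda(\rme^{\rmi\zeta\cdot x}A)\sim\sum_\kappa\frac1{\kappa!}\partial_\zeta^\kappa\sigma(x,\zeta)D^\kappa A.
\end{equation}
Third, the principal part of a decaying field is $(e+E_\nu\nu)\rme^{\rmi\zeta\cdot x-|\zeta|t}$, with $E_\nu=\rmi\zeta\cdot e/|\zeta|$. Here lengths refer to the metric of $S$. Its current is $|\zeta|e+\rmi\zeta E_\nu$. Recalling that $\dv j=-k^2E_\nu$, and writing $\zeta^\perp=\nu\wedge\zeta$, we obtain
\begin{equation}\label{L3}
\begin{gathered}
\sigma_1=\zeta^\perp\otimes\zeta^\perp/|\zeta|,\qquad\Lambda\nabla\text{ and }\dv\Lambda\text{ have order }0,\\
\dv\Lambda\nabla\text{ has order $1$ and principal symbol }k^2|\zeta|.
\end{gathered}
\end{equation}

\subsection{Evanescent corrections}
Let $\Pi_0=\chi(D_\varphi/\lambda^3)$, where $\chi\in C_0^\infty(-2,2)$ is real, even and equal to $1$ on $[-1,1]$. We set
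$$\Pi=1-\Pi_0,\qquad\cE g=(\Pi g,\Lambda\Pi g).$$

\begin{prop}\label{packets}
If $\epsilon_0$ is small, $S$ is slow and $g=O_\mu(1)$ is tangential, then there is a correction $w$ whose Cauchy data on $S$ are $\cE g$, up to a negligible term. It is bounded by $C\lambda^C$ in $\mathbb B\cap\{t\ge-1/(\lambda\mu)\}$, and $\partial_t^pw=O_\mu(\lambda^C\mu^p)$ for $|t|\le1/(\lambda\mu)$.
\end{prop}

\begin{proof}
\emph{Step 1: multipoles.} Fix a small $d_*>0$. Let $|m|\ge\lambda^3$ and $x_0\in\mathbb T^2$. With all quantities evaluated at $\bx_0=X(x_0)$, put
$$\ell=\lfloor d_*|m|\rfloor,\quad d=\frac{\ell}{|m\nabla\varphi|},\quad\bt=\frac{m\nabla\varphi}{|m\nabla\varphi|},\quad\by=\bx_0-d\nu,$$
$$q(\bx)=\frac{d\,(\nu+\rmi\bt)\cdot(\bx-\by)}{(\bx-\by)^2}.$$
Then $q(\bx_0)=1$ and $\nabla q(\bx_0)=(\rmi\bt-\nu)/d$. The interior tangent ball of radius $2d$ is enclosed by $S$. Hence, on and outside $S$,
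\begin{equation}\label{qbound}
|q(\bx)|\le\frac d{|\bx-\by|}\le\Big(1+\frac{|\bx-\bx_0|^2}{2d^2}\Big)^{-1/2}.
\end{equation}
The $\ell$-th power of the numerator of $q$ is a solid spherical harmonic. The Hankel functions satisfy $h^{(1)}_\ell(kr)=c_\ell r^{-\ell-1}(1+O(1/\ell))$, locally uniformly for complex $r\ne0$. So there is a radiating solution of the Helmholtz equation, singular only at $\by$, of the form
$$p=q^\ell\,|\bx-\by|^{-1}(1+O(1/\ell)).$$
Consider the fields $E^1_{x_0}=\ell^{-1}\nabla\wedge(p\,\nu(x_0))$ and $E^2_{x_0}=\ell^{-1}\nabla\wedge E^1_{x_0}$. Up to $O(1/\ell)$, their traces at $\bx_0$ are nonzero multiples of $\nu\wedge\bt$ and of $\bt$.

\emph{Step 2: these fields are exponentially close to corrections.} Let $\mathsf R_s$ be the rotations about the axis of the body under consideration. Suppose first that $X=X_0$. Then $\partial_sq(\mathsf R_s\bx_0)=0$ at $s=0$, because the orbit is orthogonal to $\nu$ and $\bt$. By \eqref{qbound}, for $\bx$ in a bounded set outside the body and for small real $s$,
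$$|q(\mathsf R_{\rmi s}\bx)|\le1-c|\bx-\bx_0|^2+C|s||\bx-\bx_0|+Cs^2\le\rme^{C's^2}.$$
Fix a small $s>0$ with $C's\le1/4$. By continuity there are $d_0>0$ and $\epsilon_0\ll d_0$ such that $|q(\mathsf R_{\pm\rmi s}\bx)|\le\rme^{s/2}$ for all slow $X$, also when $\bx$ lies at depth at most $d_0$ in the reference body. In this rotation invariant region, the component of $p$ of index $n$ is $O(\rme^{\ell s/2-|n|s})$. So the sum $\tilde p$ of the components with $|n|\le\ell$ differs from $p$ by $O(\rme^{-\ell s/2})$.

We have $\tilde p(\bx)=\int p(\mathsf R_{-s'}\bx)\mathsf D_\ell(s')\,\rmd s'$, with $\mathsf D_\ell$ the Dirichlet kernel. At the complex points of Lemma~\ref{dist} we have $|q|\le Cd_*$, with $C$ independent of $d_*$. For a ring, the contour shift multiplies $\mathsf D_\ell$ by at most $\rme^{C\ell}$. For the wire, $\tilde p$ is a trigonometric polynomial of degree $\ell$ in $z/R$, so its extension to complex $z$ costs at most $\rme^{C\ell}$. Therefore the two fields built from $\tilde p$ have traces of size $O((Cd_*)^\ell)$ in $\cA_1$ or in $\cA_2$, respectively. They have the same size near $\partial\mathbb B$. We fix $d_*$ with $Cd_*<1/2$. Corollary~\ref{complete} then gives corrections $\tilde E^1_{x_0},\tilde E^2_{x_0}$ which differ from $E^1_{x_0},E^2_{x_0}$ by $O(\rme^{-c\ell})$ in $\mathbb B$, down to depth $d_0/2$ in the bodies.

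\emph{Step 3: superposition.} For $A=(A_1,A_2)=O_\lambda(1)$ set
\begin{equation}\label{superp}
w_m[A]=\ell\int_{\mathbb T^2}\rme^{\rmi m\varphi_0}\big(A_1(x_0)\tilde E^1_{x_0}+A_2(x_0)\tilde E^2_{x_0}\big)\,\rmd x_0.
\end{equation}
We evaluate it at $(x,t)$, $|t|\le1/|m|$, and put $x_0=x+v$. Up to exponentially small terms, $\rme^{-\rmi m\varphi}w_m[A]$ is a Laplace integral over small $v$ with exponent $\ell\Theta$, where $\Theta=\log q+\rmi(m/\ell)v_\varphi$. By the choice of $d$ and $\bt$, $\Theta$ vanishes to second order at $v=0$ when $t=0$. Thus $\Theta=O_\lambda(|v|^2+|t|)$ as a function of $x$. Also $\Re\Theta\le-c|v|^2+C|t|$ by \eqref{qbound}. The substitution $v=\ell^{-1/2}v'$ now gives
$$\partial_t^pw_m[A]=\rme^{\rmi m\varphi}O_\lambda(|m|^p).$$
It also shows that the trace on $S$ is $\rme^{\rmi m\varphi}(\mathsf MA+O_\lambda(\lambda\ell^{-1/2}))$. Here $\mathsf M=O_\lambda(1)$ is a nonzero Gaussian integral times the matrix of the two traces found in Step 1, so it is uniformly invertible.

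Since $\lambda\ell^{-1/2}=O(\lambda^{-1/2})$, finitely many iterations give any prescribed trace $\rme^{\rmi m\varphi}O_\lambda(1)$, up to a negligible term. For this field $j-\Lambda e$ has the form $\rme^{\rmi m\varphi}O_\lambda(\lambda^C)$ and satisfies \eqref{L1}. Hence it is negligible. Finally we expand $\Pi g=\sum_mg_m(\psi)\rme^{\rmi m\varphi}$. We have $g_m=O_\lambda((1+|m|/\mu)^{-s})$ for all $s$, so it is enough to add the fields for $\lambda^3\le|m|\le\lambda\mu$.
\end{proof}

\subsection{The effect of corrugations}
Let $Y:\mathbb T^2\to\mathbb R^3$ be small. A field $E$, regarded as a $1$-form, has zero trace on the surface $X+Y$ if and only if the pull-back $(X+Y)^*E$ vanishes. We expand in $Y$ and use $LE=0$ to eliminate normal derivatives. This gives
\begin{equation}\label{taylor}
(X+Y)^*E=e-\cB(Y)U,\qquad\cB(Y)\sim\sum_{p\ge1}\cB_p(Y,\dots,Y).
\end{equation}
Here $\cB_p$ is $p$-linear in $(Y,\partial Y)$ and is a differential operator in $U$ of order at most $Cp$, with coefficients $O_\lambda(\lambda^{Cp})$. For a normal displacement we have exactly
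$$(X+h\nu)^*E=e+\rmd\int_0^hE\cdot\nu\,\rmd t+\int_0^h\iota_\nu\rmd E\,\rmd t.$$
Hence $\cB_2(h_1\nu,h_2\nu)$ depends only on the product $h_1h_2$, and
\begin{equation}\label{B1}
\cB_1(h\nu)U=hj+k^{-2}\nabla(h\dv j).
\end{equation}

Once the oscillating part of the error is absorbed by Proposition~\ref{packets}, the displacement acts through $\cB(1-\cE\cB)^{-1}$. The derivative of this operator at $Y$ in the direction $Z$ is
$$\mathcal D(Y)[Z]=(1-\cB\cE)^{-1}\,\cB'(Y)[Z]\,(1-\cE\cB)^{-1},\qquad\cB=\cB(Y).$$
The inverses stand for truncated Neumann series. We set $P'=2P+1$ and $s_0=3P'+1$.

\begin{prop}\label{rank}
There are integers $M\ge4$, $M_1$, and real displacements $H_\lambda(\tilde X)$, defined for slow $\tilde X$, with the following properties. The displacement $H_\lambda(\tilde X)$ is a sum of a fixed number of terms $\mathbf h(\partial\tilde X)\rme^{\rmi(m\varphi+n\psi)}$. The functions $\mathbf h$ are fixed, analytic and equivariant under rotations, $|m|\le4\lambda^M$, and $n\in n_0\mathbb Z$ is bounded.

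Let $\mu=\lambda^{M(2M+4)}$ and $\tau=\lambda^{-K}$, with $K$ large. Let $X,\tilde X$ be slow, with $|X-\tilde X|\le\lambda^{-M_1}$, and let $Y=\tau H_\lambda(\tilde X)+O_\mu(\tau^4)$. Let $B$ be a real symmetric differential operator on tangential vector fields of $S$, of order at most $P'$, with coefficients $O_{\lambda^3}(1)$. Then there is a real displacement $Z$ such that
$$\Pi_0\mathcal D(Y)[Z]U_0=BJ+O_\mu(\lambda^{-s_0})$$
whenever $J=O_\lambda(1)$ and $U_0=(0,J)+O_{\lambda^3}(\tau^{1/2})$. It is a sum of a fixed number of terms $c\,\rme^{\rmi\zeta\cdot x}\nu$, with $|\zeta|\le C\lambda^M$ and $c=O_{\lambda^3}(\tau^{-3}\lambda^C)$.
\end{prop}

\begin{proof}
Let $\mu_1=\lambda^{3P'+s_0+5}$ and $\mu_2=\lambda^M$, with $M$ to be chosen.

\emph{Step 1: the four-wave term.} Let $\omega=(\zeta,\zeta',\xi)\in\mathbb R^6$ be within distance $\mu_1/2$ of $\omega_0=((\mu_2,0),(3\mu_2,0),(\mu_1,0))$. For $b,c=O_{\lambda^3}(1)$ put
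\begin{equation}\label{four}
h_1=b\,\rme^{\rmi\zeta\cdot x},\quad h_2=\rme^{\rmi(\xi-\zeta)\cdot x},\quad h_3=\rme^{\rmi\zeta'\cdot x},\quad h_4=c\,\rme^{-\rmi(\xi+\zeta')\cdot x}.
\end{equation}
Let $\Phi_\omega[b,c]J$ be the coefficient of $s_1s_2s_3s_4$ in $\cB(1-\cE\cB)^{-1}(0,J)$ for the displacement $\sum s_ih_i\nu$. It is a sum over the ordered partitions of $\{1,2,3,4\}$, with one factor $\cB_p$ for each block and $\cE$ between consecutive blocks. The four frequencies add up to zero, but every proper partial sum has a large $\varphi$-component. So $\Pi$ acts as the identity, and \eqref{L2} defines $\Phi_\omega$ for all real $\omega$. For an absolute constant $C_0$,
\begin{equation}\label{Phibound}
\partial_\omega^\kappa\Phi_\omega[b,c]J=O_{\lambda^3}(\mu_2^{C_0}\mu_1^{-|\kappa|}).
\end{equation}

The terms in which some $\cE$ acts at the frequency $\pm\xi$ add up to
$$(Q_{34}\cE Q_{12}+Q_{12}\cE Q_{34})(0,J),$$
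where $Q_{34}$ is defined in the same way as
$$Q_{12}=2\cB_2(h_1\nu,h_2\nu)+\cB_1(h_1\nu)\cE\cB_1(h_2\nu)+\cB_1(h_2\nu)\cE\cB_1(h_1\nu).$$
In all the other terms every $\cE$ acts at a frequency comparable to $\mu_2$. These terms satisfy \eqref{Phibound} with $\mu_2^{-|\kappa|}$ in place of $\mu_1^{-|\kappa|}$. By \eqref{L3} and \eqref{B1}, on data of frequency $0$ or $-\xi$,
\begin{equation}\label{Q}
Q_{12}(e,j)=2h_1h_2\,\sigma_1(x,\zeta)j+2k^{-2}\nabla\big(h_1h_2|\zeta|\dv j\big)+\dots
\end{equation}
The omitted terms have order zero in $\zeta$. That is, their derivatives $\partial_\zeta^\kappa\partial_\xi^\alpha$ are $O(\mu_1^C\mu_2^{-|\kappa|})$ as operators between amplitudes.

\emph{Step 2: isolating a component of $\Lambda$.} Let $\bt=\nabla\varphi/|\nabla\varphi|$, and let $\bn,\bn'$ range over the two null vectors $\bt\pm\rmi\,\nu\wedge\bt$. The tensors $\partial_s^\gamma\sigma_1(x,(1,s))|_{s=0}$, $\gamma=0,1,2$, form a basis of the symmetric tangential tensors. Let $b_{\bn\gamma}(x)$ be the coordinates of $\bn\otimes\bn$ in this basis. We have $\operatorname{tr}\sigma_1=|\zeta|$ and $\bn\cdot\bn=0$. So this combination of derivatives annihilates the second term in \eqref{Q}.

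Let $\Lambda^{\bn'\bn}$ be the scalar operator $u\mapsto\bn'\cdot\Lambda(u\bn)$. For $|\alpha|>C_0$ we conclude that, at $\omega=\omega_0$,
\begin{multline}\label{key}
\sum_{\gamma,\gamma'=0}^2\mu_2^{\gamma-1}(3\mu_2)^{\gamma'-1}\partial_{\zeta_\psi}^\gamma\partial_{\zeta'_\psi}^{\gamma'}\partial_\xi^\alpha\,\Phi_\omega[b_{\bn\gamma},c\,b_{\bn'\gamma'}]J\\
=4(A+A^T)J+O_{\lambda^3}(\mu_1^C/\mu_2),\qquad AJ=c\,\bn'\,(\partial_\xi^\alpha\Lambda_\xi^{\bn'\bn})(\bn\cdot J).
\end{multline}
Here $C$ does not depend on $M$. The transpose comes from $Q_{12}\cE Q_{34}$ and the symmetry of $\Lambda$.

\emph{Step 3: the operators $A$ span.} Put $\xi_\pm=(\bt\pm\rmi\,\nu\wedge\bt)\cdot\xi$. By \eqref{L3}, the principal symbol $\varsigma$ of $\Lambda^{\bn'\bn}$ is a nonzero multiple of $\xi_+^p\xi_-^{1-p}$, with $p\in\{-1/2,1/2,3/2\}$. Its derivatives in $\xi_+,\xi_-$ are nonzero multiples of distinct monomials with half-integer exponents. So no nontrivial combination of derivatives of $\varsigma$ is a polynomial. By analyticity and compactness, there is $C_1$ such that the matrix
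$$\big(\partial_\xi^{\alpha+\kappa}\varsigma(x,(1,0))\big),\qquad C_0<|\alpha|\le C_1,\quad|\kappa|\le P',$$
has uniformly independent columns, the columns being indexed by $\kappa$. For the full symbol at $\xi=(\mu_1,0)$, the same entries multiplied by $\mu_1^{|\alpha|+|\kappa|-1}$ differ from these by $O_\lambda(\lambda/\mu_1)$.

Write $BJ=16\sum_{\bn,\bn'}\bn'B^{\bn'\bn}(\bn\cdot J)$. By \eqref{L2} we can find $c_\alpha=O_{\lambda^3}(\mu_1^{P'+|\alpha|-1})$ such that $\sum_\alpha c_\alpha\partial_\xi^\alpha\Lambda_\xi^{\bn'\bn}$ and $B^{\bn'\bn}$ have the same coefficients of $D^\kappa$ for $|\kappa|\le P'$. The other coefficients are $O_{\lambda^3}(\mu_1^{P'-|\kappa|})$. Their contribution, also after transposition, is $O_{\lambda^3}(\lambda^{3P'+3}/\mu_1)$. We sum \eqref{key} over $\alpha,\bn,\bn'$ and fix $M$ so large that the total error is $O_{\lambda^3}(\lambda^{-s_0})$. The main term of the sum is $BJ/2$.

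\emph{Step 4: the choice of frequencies.} For $\bz\in\mathbb Z^6$ let
$$\omega_\bz=\omega_0+(\lambda^4z_1,n_0z_2,\lambda^4z_3,n_0z_4,\lambda^4z_5,n_0z_6).$$
Given an integer $D_0$, choose six disjoint finite sets $\mathcal Z_{\bn\gamma}\subset\mathbb Z^6$ with two properties. First, no nonzero polynomial of degree at most $D_0$ vanishes on one of the sets. Second, the numbers $z_1$, $z_5-z_1$, $z_3$, taken over all points of all the sets, satisfy no nontrivial integer relation whose coefficients have moduli adding up to at most $6$. Both properties hold for generic choices.

By the first property, Taylor's formula and \eqref{Phibound}, each derivative in \eqref{key} is a combination, with bounded weights, of the values at $\omega_\bz$, $\bz\in\mathcal Z_{\bn\gamma}$. The error is $O_{\lambda^3}(\mu_2^{C_0}(\lambda^4/\mu_1)^{D_0+1})$. We fix $D_0$ large. As $\Phi$ is linear in $c$, we obtain $c_\bz=O_{\lambda^3}(\lambda^C)$ with
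\begin{equation}\label{sample}
\sum_{\bn,\gamma}\sum_{\bz\in\mathcal Z_{\bn\gamma}}\Phi_{\omega_\bz}[b_{\bn\gamma},c_\bz]J=\tfrac12BJ+O_{\lambda^3}(\lambda^{-s_0}).
\end{equation}
With $h_1,\dots,h_4$ given by \eqref{four} for $\omega_\bz$, $b_{\bn\gamma}$ and $c_\bz$, we define
$$H_\lambda=2\Re\sum_{\bn,\gamma,\bz}(h_1+h_2+h_3)\nu,\qquad Z=2\tau^{-3}\Re\sum_{\bn,\gamma,\bz}h_4\nu.$$
In $H_\lambda(\tilde X)$, the quantities $b_{\bn\gamma}$ and $\nu$ are those of $\tilde X$.

\emph{Step 5: conclusion.} Expand $\mathcal D(Y)[Z]U_0$ in $Y$. The terms of degree at least four, and those containing $Y-\tau H_\lambda$, are $O_\mu(\tau\lambda^C)$. Every other term has the form $\rme^{\rmi m\varphi}O_{\lambda^3}(\tau^{-3}\lambda^C)$ with $m\in\lambda^4\mathbb Z$. Its image under $\Pi_0$ is negligible unless $m=0$. By the second property in Step 4, $m=0$ only for the terms of \eqref{sample} and their conjugates.

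In these terms we replace $\tilde X$ by $X$ and $U_0$ by $(0,J)$. The error is $O_{\lambda^3}(\lambda^{C-M_1}+\tau^{1/2}\lambda^C)$. We fix $M_1$ large and then take $K$ large. Since $\Lambda$, $\cB$ and $B$ are real, the conjugate terms contribute the other half of $BJ$.
\end{proof}

The next lemma provides the operator $B$. The only obstruction to its existence is the flux.

\begin{lem}\label{algebra}
Let $J_{\mathsf a}$ and $g_{\mathsf a}$ be real tangential vector fields on a component $S_i$ of a slow surface. Assume that $\|J_{\mathsf a}-j^0_{\mathsf a}\|_{C^P}\le2\epsilon_0$, that $\partial^\alpha J_{\mathsf a}=O_\lambda(1)$ for $|\alpha|\le P$, and that
$$g_{\mathsf a}=O_{\lambda^3}(\varepsilon),\qquad\Big|\int_{S_i}(g_{\mathsf a}\cdot J_{\mathsf b}-g_{\mathsf b}\cdot J_{\mathsf a})\Big|\le\varepsilon'.$$
Then there is a real symmetric differential operator $B$ of order at most $P'$, with coefficients $O_{\lambda^3}(\varepsilon\lambda^{3P'})$, such that $BJ_{\mathsf a}=g_{\mathsf a}+O_\lambda(\varepsilon'\lambda^P)$ for all $\mathsf a$.
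\end{lem}

\begin{proof}
By \eqref{jets}, if $\epsilon_0$ is small, there are scalar-valued differential operators $\mathsf L_{\mathsf a}$ of order $P$, with coefficients $O_\lambda(1)$, such that $\mathsf L_{\mathsf a}J_{\mathsf b}=\delta_{\mathsf{ab}}$. Write
$$g_{\mathsf a}\cdot J_{\mathsf b}=s_{\mathsf{ab}}+\dv V_{\mathsf{ab}}+c_{\mathsf{ab}},$$
where $s$ is symmetric, $V$ and $c$ are antisymmetric, and $c_{\mathsf{ab}}=O(\varepsilon')$ is constant. Up to the area factor, $V$ is obtained by convolution with the integrable kernel of $\nabla\Delta^{-1}$ on the flat torus. So $V=O_{\lambda^3}(\varepsilon)$.

The operators $C_{\mathsf{ab}}=s_{\mathsf{ab}}+2V_{\mathsf{ab}}\cdot\nabla+\dv V_{\mathsf{ab}}$ satisfy $C_{\mathsf{ab}}^T=C_{\mathsf{ba}}$. With $B_0=\sum g_{\mathsf a}\mathsf L_{\mathsf a}$, the operator
$$B=B_0+B_0^T-\sum_{\mathsf a,\mathsf b}\mathsf L_{\mathsf a}^TC_{\mathsf{ab}}\mathsf L_{\mathsf b}$$
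is symmetric, and $BJ_{\mathsf b}=g_{\mathsf b}+\sum_{\mathsf a}\mathsf L_{\mathsf a}^Tc_{\mathsf{ab}}$.
\end{proof}

\section{The iteration}\label{sec5}

\begin{defn}\label{state}
Let $\tau=\lambda^{-K}$ and $\delta=\lambda^{-M-2}$. A \emph{state} of level $(\lambda,K,\beta_0)$ consists of slow $X,\tilde X$, with $|X-\tilde X|\le\lambda^{-M_1}$, and of fields $u_1,\dots,u_N$ with the following properties. The distance $t$ and the currents $j_l$ refer to the surface $X$.
\begin{enumerate}[i)]
\item $u_l$ is defined in $\{t>-\delta\}\setminus F$, its trace vanishes on $\Gamma\cup\partial F$, and $u_l-\E^i_l$ is radiating.
\item $|u_l|\le\lambda$ in $\mathcal N\cap\{t>-\delta\}$, and $|\partial_\psi^\beta u_l|\le\lambda^{1+\beta}$ for $|t|<\delta$ and $\beta\le\beta_0$.
\item $\|X-X_0\|_{C^{P+4}}+\sum_l\|j_l-j_l^0\|_{C^P}\le\epsilon_0-2/\lambda$.
\item $|(X+\tau H_\lambda(\tilde X))^*u_l|\le\tau^9$.
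\end{enumerate}
\end{defn}

\begin{prop}\label{step}
For every large $K$ there are $\beta(K)$ and $\lambda(K)$, independent of $F$, with the following property. Let $\lambda\ge\lambda(K)$, $\lambda'=\lambda^{2M+4}$ and $K'\in\{K,K+1\}$. For every state of level $(\lambda,K,\beta(K))$ there is a state of level $(\lambda',K',\beta(K'))$, denoted by primes, such that
$$|X'-X|\le\lambda\tau,\qquad|u'_l-u_l|\le\tau\quad\text{in }\mathbb B\cap\{t'>-\delta'\}.$$
\end{prop}

\begin{proof}
Let $\mu=(\lambda')^M$. We take $K$ so large that $\tau^{1/2}\lambda^C\le1/\lambda$ for all the exponents $C$ that occur below. The construction consists of a number of operations depending only on $K$. Each estimate for it involves finitely many seminorms of the data. So the symbols $O_\mu$ are needed only up to a finite order of differentiation, and this order determines $\beta(K)$.

\emph{Step 1: adding the next corrugation.} By ii), interior estimates and interpolation, $\partial_t^pu_l=O_\mu(\lambda\mu^p)$ for $|t|\le\delta/2$. We start from
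$$Y=\tau H_\lambda(\tilde X)+\tau'H_{\lambda'}(X).$$
Since $\tau'\le\tau^{12}$, interpolation with iv) shows that the error $f_l=(X+Y)^*u_l$ is $O_\mu(\tau^8)$.

\emph{Step 2: reducing the error.} Suppose that $Y=\tau H_\lambda(\tilde X)+O_\mu(\tau^4)$ and $f_l=O_\mu(\varepsilon)$, with $\varepsilon\le\tau^8$. We claim that the error can be reduced to $O_\mu(\varepsilon/\lambda)$ by adding a real displacement to $Y$ and corrections to the $u_l$, all of size $O_\mu(\varepsilon\tau^{-3}\lambda^C)$.

Let $U_l=(e_l,j_l)$ be the Cauchy data on $S$ and put $J_l=j_l-\Lambda e_l$. By \eqref{taylor}, $e_l=O_\mu(\tau\lambda^C)$. Hence $J_l$ is within $2\epsilon_0$ of $j_l^0$ in $C^P$. Interpolating with \eqref{L1}, we get $\partial^\alpha J_l=O_\lambda(1)$ for $|\alpha|\le P$.

We first arrange that, on each component,
\begin{equation}\label{compat}
\int_{S_i}(f_{\mathsf a}\cdot J_{\mathsf b}-f_{\mathsf b}\cdot J_{\mathsf a})=O(\varepsilon\tau\lambda^C).
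\end{equation}
On the rings, the matrix $\int_{S_{i'}}w_{i\mathsf a}\cdot J_{\mathsf b}$ is close to the identity by Lemma~\ref{moments}, provided $\epsilon_0$ and $\eta_0$ are small. Adding to $u_l$ a combination of the $w_{i\mathsf a}$ with coefficients $O(\varepsilon)$, we make all the integrals $\int_{S_i}f_l\cdot J_{\mathsf b}$ of size $O(\varepsilon\tau\lambda^C)$. The error is still $O_\mu(\varepsilon)$, and we keep the same notations. On the wire \eqref{compat} is automatic. Indeed, up to $O(\varepsilon\tau\lambda^C)$ its left-hand side is the flux \eqref{flux} of $u_{\mathsf a}$ and $u_{\mathsf b}$ through $X+Y$. This equals the flux through $\Gamma$, which is zero.

As $J_{\mathsf b}=O_\lambda(1)$, \eqref{compat} also holds with $\Pi_0f$ in place of $f$. Lemma~\ref{algebra} gives one operator $B$ such that $BJ_l=\Pi_0f_l+O_\lambda(\varepsilon\tau\lambda^C)$ for all $l$.

We now drop the subscript $l$. We have $U=U_0+\cE e$, where
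$$U_0=(\Pi_0e,\,J+\Lambda\Pi_0e)=(0,J)+O_{\lambda^3}(\tau\lambda^C).$$
Since $e=f+\cB U$, it follows that $U=(1-\cE\cB)^{-1}(U_0+\cE f)$. We apply Proposition~\ref{rank} to $\varepsilon^{-1}\lambda^{-3P'}B$ and rescale. This gives a real $Z=O_\mu(\varepsilon\tau^{-3}\lambda^C)$, the same for all $l$, with
$$\Pi_0\mathcal D(Y)[Z]U_0=\Pi_0f+O_\mu(\varepsilon/\lambda).$$
Define
$$g=(1-\cB\cE)^{-1}\big(\cB'(Y)[Z]U-f\big)=O_\mu(\varepsilon\tau^{-3}\lambda^C).$$
Then
$$\Pi_0g=\Pi_0\mathcal D(Y)[Z]U_0-\Pi_0f+O_\mu\big((\varepsilon\tau+\varepsilon^2\tau^{-3})\lambda^C\big)=O_\mu(\varepsilon/\lambda).$$
We add $Z$ to $Y$. We add to $u$ the correction with Cauchy data $\cE g$ given by Proposition~\ref{packets}. By \eqref{taylor}, the new error is
$$f+\Pi g-\cB\cE g-\cB'(Y)[Z]U+O_\mu(\varepsilon^2\tau^{-6}\lambda^C)=-\Pi_0g+O_\mu(\varepsilon\tau^2\lambda^C).$$
This proves the claim.

\emph{Step 3: the new state.} We repeat Step 2 until the error is $O_\mu((\tau')^{10})$. The accumulated displacement $Z$ and corrections $w_l$ are $O_\mu(\tau^4)$, so the assumptions of Step 2 persist. They are determined by the amplitudes $c$ of Proposition~\ref{rank}, the amplitudes $A$ in \eqref{superp}, and finitely many constants. We truncate the Fourier series of all these amplitudes at degree $\lambda^4$. This changes the error negligibly. After the truncation, derivatives of \emph{every} order are controlled by Bernstein's inequality.

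Let $u_l'=u_l+w_l$ and $\tilde X'=X$. Let $X'$ be the Fourier truncation of $X+\tau H_\lambda(\tilde X)+Z$ at degree $\sqrt{\lambda'}=\lambda^{M+2}$. This truncation is negligible too. For large $\lambda$ we obtain i), iv), the two stated bounds, and $|X'-\tilde X'|\le(\lambda')^{-M_1}$. The left-hand side of iii) changes by $O(\tau\lambda^C)$, which is less than $1/\lambda$, so iii) persists.

It remains to check ii). In the new coordinates, for $|t'|<\delta'$, interior estimates give $|\partial_\psi^\beta u_l|\le C_\beta\lambda(\lambda')^{\beta/2}$ for all $\beta$. In the old coordinates, each derivative of $w_l$ costs at most $\lambda^4$ in $\psi$, and at most $\lambda\mu$ in $\varphi$ or $t$. The two coordinate systems differ by a map whose $\psi$-derivatives of order $\beta$ are $O(\delta'(\lambda')^{\beta/2})$. Since $\delta'\lambda\mu\le1$, we get $|\partial_\psi^\beta w_l|\le C_\beta(\lambda')^{\beta/2}$ in the new coordinates. So ii) holds up to the order $\beta(K')$ if $\lambda(K)$ is large. Notice that $\beta(K)$ was chosen without reference to $\beta(K')$.
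\end{proof}

\begin{prop}\label{start}
For every large $K$, every $\beta_0$ and all large $\lambda$, there are an $\eta_0$-weak union of spheroids $F$ and a state of level $(\lambda,K,\beta_0)$.
\end{prop}

\begin{proof}
Take $\tilde X=X_0$. We first solve the problem near each body separately. We look for fields $v_l=v_l^0+\sum_{p=1}^9\tau^pv_l^p$ and for wire parameters $\bb+\sum_{p=1}^9\tau^p\bb^p$, which define $X$. We require the Taylor coefficients in $\tau$ of $(X+\tau H_\lambda(X_0))^*v_l$ to vanish up to order $9$.

Near a ring, this prescribes the trace of $v_l^p$ in terms of lower order data. We take the radiating field outside that ring, by (F1).

Near the wire, $v_l^p$ must be a field in $\Omega$ with zero trace on $\Gamma$ and with trace $f_l^p+\cB_1(h\nu)(0,j_l^0)$ on $\partial T_0$. Here $f_l^p$ is known and $h$ is the normal displacement due to $\bb^p$. All indices of these data are congruent to $n_l$ modulo $n_0$. By (F1) and the choice of $n_0$, the only solvability condition is
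$$\int_{\partial T_0}f_l^p\cdot\overline{j_l^0}+\int_{\partial T_0}h\big(|j_l^0|^2-k^{-2}|\dv j_l^0|^2\big)=0.$$
The first integral is real. Indeed, the flux of the partial sum of order $p-1$ and its conjugate through the displaced wire is zero, and we take the coefficient of $\tau^p$. By Hadamard's formula, the second integral is a nonzero multiple of the variation of the $l$-th eigenvalue. So Proposition~\ref{cavity} determines a real $\bb^p$ satisfying the $N$ conditions. We take $v_l^p$ orthogonal to the eigenfunctions.

By induction and the analytic estimates in (F2), applied at the scale $\lambda^{-M}$, each $v_l^p$ extends to a complex neighbourhood of the boundary of width $c\lambda^{-M}$. It is bounded there and outside the body by $\lambda^C$, and so is $\bb^p$. Its indices are bounded independently of $\lambda$. Hence the $v_l$ are defined for $t>-3\delta$ and satisfy ii), iii) and iv) with strict inequalities, the error being $O(\tau^{10}\lambda^C)$.

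Now fix $\lambda$. It remains to approximate these local fields in $\mathcal N\cap\{t\ge-2\delta\}$ by fields satisfying i). Drop $l$ and call $v^{(i)}$ the field near $T_i$. Let $\chi_i$ be a rotation invariant cutoff, equal to $1$ near $\{t\ge-2\delta\}$ and to $0$ near $\{t\le-3\delta\}$. Put $w_i=\cG L(\chi_iv^{(i)})$. Then $v^{(i)}-w_i$ extends as a field to a neighbourhood of $T_i^+$, or to $W$ if $i=0$. By the remarks after Lemma~\ref{dist}, the trace of $w=\sum_iw_i$ on $\Gamma$ is a trigonometric polynomial plus arbitrarily small elements of $\cA_1$ and $\cA_2$.

By Lemma~\ref{density}, there is an entire field $V$ such that $V+w$ is arbitrarily close to $v^{(i)}$ on $T_i^+$, for $i\ge1$, and has trace $f_1+f_2$ on $\Gamma$ with $(f_1,f_2)$ arbitrarily small in $\cA_1\times\cA_2$. Then $V+w-v^{(0)}$ is a field in $W$ with small trace, so it is small as well.

Finally we apply Proposition~\ref{cloud} to the $N$ fields $V$, with $\eta$ very small. We set $u=\E^i+\cF\E^i+w+w'$, where $w'$ is given by Corollary~\ref{complete} and cancels the traces on $\Gamma$ and $\partial F$. In $\mathcal N\cap\{t\ge-2\delta\}$, the field $u$ is as close to $V+w$ as we wish.
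\end{proof}

\section{Application to the inverse scattering problem}\label{sec6}

\subsection{Statement of the non-uniqueness results}

\begin{thm}\label{main}
Let $k>0$ and let $\E^i_1,\dots,\E^i_N$ be any finite family of plane waves \eqref{plane}. There exist two obstacles $\Sigma\subsetneq\Sigma'$ in $\mathbb R^3$, with $C^\infty$ boundaries and connected complements, with the following property. For each $l=1,\dots,N$, the solutions of \eqref{direct} for $\Sigma$ and for $\Sigma'$, with incident field $\E^i_l$, coincide in $\mathbb R^3\setminus\Sigma'$. In particular, their far-field patterns coincide on $\mathbb S^2$.
\end{thm}

Exchanging the electric and magnetic fields gives the same result for perfectly magnetic conductors. Although polyhedra are determined by one measurement, we also have the following consequence.

\begin{cor}\label{poly}
For any $k$ and any finite family of plane waves, there are uniformly bounded and uniformly Lipschitz polyhedral obstacles $\Sigma_n,\Sigma_n'$ whose Hausdorff distance is bounded from below, while the differences of their far-field patterns tend to zero.
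\end{cor}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\textnormal{\ref{main}}]
By linearity we may assume that the waves are linearly independent. By a dilation we may assume that $k$ is the wavenumber of Proposition~\ref{cavity}.

Fix a large $K_0$. Proposition~\ref{start} gives $F$ and a state of level $(\lambda_0,K_0,\beta(K_0))$ with $\lambda_0\ge\lambda(K_0)$. From now on $F$ is fixed. We apply Proposition~\ref{step} repeatedly, with $\lambda_{n+1}=\lambda_n^{2M+4}$. We take $K_{n+1}=K_n+1$ if $\lambda_{n+1}\ge\lambda(K_n+1)$, and $K_{n+1}=K_n$ otherwise. Then $K_n\to\infty$. Call $X^n$ and $u_l^n$ the resulting surfaces and fields.

By Bernstein's inequality, $\|X^{n+1}-X^n\|_{C^s}\le C_s\lambda_n^{C(s+1)-K_n}$. This is summable for every $s$. So $X^n$ converges in $C^\infty$ to some $X^\infty$, which is an embedding by iii). It bounds solid tori $T_0^\infty,\dots,T_I^\infty$ close to the reference ones. We set
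$$\Sigma=T_0^\infty\cup\bigcup_{i=1}^IT_i^\infty\cup F,\qquad\Sigma'=W\cup\bigcup_{i=1}^IT_i^\infty\cup F.$$
Both sets are finite disjoint unions of smooth solid tori and spheroids, so their complements are connected. Clearly $\Sigma\subsetneq\Sigma'$.

Since $|X^\infty-X^n|\le2\lambda_n\tau_n<\delta_n/2$, the field $u_l^n$ is defined down to depth $\delta_n/2$ in the limit tori. By interior estimates, the $C^s$ norm of $u_l^{n+1}-u_l^n$ in $B_{\varrho-1}\setminus\Sigma$ is also bounded by $C_s\lambda_n^{C(s+1)-K_n}$. Outside a slightly smaller ball, these differences are radiating and have zero trace on $\partial F$, so they are controlled by (F1). Hence $u_l^n$ converges to a field $u_l$ in $\mathbb R^3\setminus\Sigma$ which is smooth up to the boundary. The difference $u_l-\E^i_l$ is radiating, and the trace of $u_l$ vanishes on $\Gamma\cup\partial F$.

By ii) and iv), $|(X^\infty)^*u_l^n|\le\tau_n\lambda_n^C\to0$. So the trace of $u_l$ vanishes on all of $\partial\Sigma$. Thus $u_l$ solves \eqref{direct} for $\Sigma$, and its restriction solves \eqref{direct} for $\Sigma'$.
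\end{proof}

\begin{proof}[Proof of Corollary~\textnormal{\ref{poly}}]
Approximate $\partial\Sigma$ and $\partial\Sigma'$ by fine shape-regular triangulations. Among uniformly bounded and uniformly Lipschitz obstacles, the solution of \eqref{direct} is continuous in $L^2_{loc}$ with respect to the Hausdorff distance \cite[Section~5]{LRX}. Hence so is the far-field pattern.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Proposition~\textnormal{\ref{cloud}}]
\emph{Step 1: elementary families.} For a spheroid $D\subset B_1$, let $A_D(\omega,\bd)\bp$ be the far-field pattern of the wave \eqref{plane} in the direction $\omega$. For $\omega\ne\pm\bd$, the maps $A_D(\omega,\bd):\bd^\perp\to\omega^\perp$ span all linear maps as $D$ varies. Indeed, by Rayleigh's approximation \cite{DK}, a small spheroid scatters to leading order as an electric and a magnetic dipole. The principal polarisabilities are $|D|/N_i$ and $-|D|/(1-N_i)$, where the $N_i$ are the depolarisation factors. For a thin needle with axis $\bt$ these factors tend to $(0,1/2,1/2)$. So the span contains the compression of $\bt\otimes\bt$ for every $\bt$, hence of every symmetric matrix. For $\omega\neq\pm\bd$, these compressions are all the linear maps.

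Given $D$, a direction $\bd$ and a smooth function $b$ with $|b|\le1$, define $v=(v_1,\dots,v_N)$ by
$$v_l(\bx)=\int_{\mathbb S^2}b(\omega)A_D(\omega,\bd)\bp_l\,\rme^{\rmi k\omega\cdot\bx}\,\rmd\omega\quad\text{if }\bd_l=\bd,\qquad v_l=0\quad\text{otherwise}.$$
We call such a family elementary. It tends to zero at infinity. The $\bp_l$ belonging to one direction are linearly independent. Hence, by (F3), positive combinations of elementary families approximate $(V_l-\E^i_l)_l$ on any ball.

\emph{Step 2: one cloud.} Fix an elementary $v$ and a small $g>0$. For large $s$, choose $\lfloor gs\rfloor$ independent random points $\by_i$ with probability density proportional to
$$\chi(|\by|/s)\Big(1+\Re\big(b(-\by/|\by|)\rme^{-\rmi k(|\by|+\bd\cdot\by)}\big)\Big),$$
where $0\le\chi\in C_0^\infty(1,2)$ is fixed and nonzero. Let $F_s=\bigcup_i(\by_i+D)$.

The probability that two points are closer than $4$ is $O(1/s)$. Given $\by_i$, the sum $\sum_{i'\ne i}|\by_i-\by_{i'}|^{-1}$ has mean $O(g)$ and variance $O(g/s)$. By Chebyshev's inequality and a union bound, with probability at least $1/2$ all these sums are at most $Cg$. A field bounded by $1$ in $B_2(\by_i)$ is scattered by the $i$-th body into a field bounded by $C/|\bx-\by_i|$ outside that ball. So the multiple scattering series converges. For an incident field bounded by $1$ near the cloud, the scattered field in $B_{s/2}$ is $O(g)$. It differs from the sum of the singly scattered fields by $O(g^2)$. In particular, $F_s$ is $O(1/s)$-weak for any fixed ball.

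On a fixed ball, the body at $\by=-|\by|\omega$ scatters $\E^i_l$ into
$$|\by|^{-1}\rme^{\rmi k(|\by|+\bd_l\cdot\by)}A_D(\omega,\bd_l)\bp_l\,\rme^{\rmi k\omega\cdot\bx}+O(s^{-2}).$$
In its expectation the phases are $|\by|+\bd_l\cdot\by$, $(\bd_l-\bd)\cdot\by$ and $2|\by|+(\bd_l+\bd)\cdot\by$. By the Riemann--Lebesgue lemma in $|\by|$, only the second one survives as $s\to\infty$, and only if $\bd_l=\bd$. The variance of the sum over the bodies is $O(1/s)$. Hence we can choose the points so that, for large $s$, $F_s$ scatters $\E^i_l$ into $c_0gv_l+O(g^2)$ on the fixed ball. Here $c_0>0$ depends only on $\chi$, and the constant in $O(g^2)$ does not depend on the ball.

\emph{Step 3: nested clouds.} Say that a family $v'$ is attainable with error $\varepsilon$ if, for every ball and every $\eta>0$, there is an $\eta$-weak union of spheroids with $|\cF\E^i_l-v'_l|\le\varepsilon+\eta$ on that ball. The empty set shows that $0$ is attainable with error $0$.

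Suppose that $v'$ tends to zero at infinity and is attainable with error $\varepsilon$. Given a ball, choose $F_s$ with $s$ large. Then choose $F'$ attaining $v'$ on $B_{3s}$, with $\eta'$ so small that the reflections between $F_s$ and $F'$ are as small as we wish. The field incident on $F_s$ is $\E^i_l$ up to $\varepsilon+o(1)$. Using $F_s\cup F'$, we see that $v'+c_0gv$ is attainable with error $(1+Cg)\varepsilon+Cg^2$.

A given positive combination of elementary families is reached in $O(n)$ steps with $g=O(1/n)$. The total error is $O(1/n)$. Taking $n$ large concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\textnormal{\ref{cavity}}]
Let $j_{m,1}$ be the first positive zero of the Bessel function $J_m$. For $m\ge2$, $j_{m,1}^2$ is a Dirichlet eigenvalue of the unit disc of multiplicity exactly two, and it is not a Neumann eigenvalue. Indeed, the recurrence relations express $J_n$, $n\ne m$, and $J_n'$ through $J_m$ and $J_{m+1}$. The coefficient of $J_{m+1}$ is a nonzero polynomial in the inverse of the argument, with rational coefficients. By Siegel's theorem $j_{m,1}$ is transcendental \cite[\S15.28]{Wat}, so it is a zero of none of these functions.

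The Dirichlet and Neumann eigenvalues of the annulus $\{a<r<1\}$ tend to those of the disc as $a\to0$. So, for small $a$, the corresponding eigenvalues with $m=l+1$, $l=1,\dots,N$, have the same two properties. Now perturb the inner boundary by $\bb$. Each of these eigenvalues splits into two analytic branches, even and odd in $\theta$. By Hadamard's formula their first variations are $\pm c_lb_l$, with $c_l\ne0$. Choose $\bb^0$ with all entries equal, small and nonzero. Near $\bb^0$ the even branches $\gamma_l(\bb)$ are simple, distinct, and not Neumann eigenvalues, and their Jacobian is invertible.

Put $\kappa=1/R$ and $\xi=n/R$. After the substitution $\vartheta=\xi z$, fields of index $n$ in $\Omega$ become fields with dependence $\rme^{\rmi\vartheta}$ for the metric
$$\rmd r^2+r^2\rmd\theta^2+\xi^{-2}(1+\kappa r\cos\theta)^2\rmd\vartheta^2.$$
Simple nonzero eigenvalues therefore depend analytically on $(\xi,\kappa,\bb)$, also near $\kappa=0$, see \cite{Kat}. For $\kappa=0$ we have a straight coaxial waveguide. Its nonzero eigenvalues are $\xi^2$ plus the Dirichlet or Neumann eigenvalues of the cross-section. So $\xi^2+\gamma_l(\bb)$ is simple.

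Fix $k_0^2>\max_l\gamma_l(\bb^0)$ and put $\xi_l^0=(k_0^2-\gamma_l(\bb^0))^{1/2}$. By the implicit function theorem, for $(\xi_1,\dots,\xi_N,\kappa,k)$ near $(\xi_1^0,\dots,\xi_N^0,0,k_0)$ there is $\bb$ for which the $N$ eigenvalues equal $k^2$. They remain simple and their Jacobian remains invertible. For large $R$ we take $\xi_l=n_l/R$, with $n_l=\lfloor R\xi_l^0\rfloor$. Finally we choose $k$ near $k_0$ so that $k^2$ is outside the discrete set of eigenvalues of $W$.
\end{proof}

\end{document}
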